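# Capacity and Dispersion of the Depolarizing Channel with PPT Assistance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tomamichel, Berta and Renes determined the finite blocklength coding rate of the qubit dephasing channel. For the depolarizing channel they obtained an outer bound and asked whether it is attained when positive partial transpose (PPT) operations are free. It is now known that it is not, but the correct rate has remained open even to first order. We determine it to second order, in every dimension and at every noise level for which it is positive. The capacity $Q(p)$ is read off from the largest subharmonic function below an explicit function on the complex plane. At blocklength $n$ and error $\varepsilon$, the optimal rate is $Q$ evaluated at the Gaussian $(1-\varepsilon)$-quantile of the error frequency, up to $O(n^{-0.51})$. The same subharmonic function gives the exact strong converse exponent. Our outer bounds also hold for unassisted codes and for codes with adaptive two-way classical communication.

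## I. Introduction

The capacity of a quantum channel describes codes of unbounded length. For a fixed number $n$ of channel uses and a tolerated error $\varepsilon$, the best rate usually differs from it by a term of order $n^{-1/2}$. Tomamichel, Berta and Renes [1] computed this term for the dephasing channel, and for the erasure channel with classical post-processing. In both cases a classical coding problem supplies matching bounds.

Their third example, the qubit depolarizing channel, was left unresolved. They showed that the outer bound for the dephasing channel with the same error probability applies to it, even with PPT assistance. They asked whether such assistance makes the two channels equivalent (see also [2]).

The PPT-assisted fidelity is given by a linear program of Rains [3, 4], and numerical solutions of this program suggested a positive answer [5]. Lami [6] then gave regularized formulas for PPT distillable entanglement and separated it from the regularized Rains bound for a Werner state. Barber and Pirandola [7] proved that every mixed entangled isotropic state lies strictly below the Rains bound, which answers the question in the negative. Second-order expansions have also recently been obtained for unassisted codes over the erasure channel [8] and over channels close to reversible ones [9]. To our knowledge, neither the PPT-assisted capacity of the depolarizing channel nor its second-order term was known.

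Here we find both by solving Rains' program asymptotically. Two earlier ideas are close to our method. Salmon [10] expressed the rate of Delsarte's linear program through an obstacle problem for subharmonic functions. Bergweiler and Eremenko [11] characterized the subharmonic limits of polynomials with positive coefficients, by sweeping mass away from the positive axis. A second-order expansion needs such an approximation with a loss of $o(\sqrt n)$ in the exponent, and we prove one.

*Outline:* Section II presents the results. Section III translates codes into polynomials. Sections IV and V prove the outer and inner bounds. The appendix contains the construction of polynomials with positive coefficients.

## II. Discussion of Results

Fix $d\ge2$. The depolarizing channel $\mathcal D_p$ applies the identity with probability $1-p$ and each of the other $d^2-1$ Weyl operators with probability $p/(d^2-1)$. We assume $0<p<q:=1-1/d$, since for $p\ge q$ its Choi state is separable. Rates are in nats, $h$ is the binary entropy, and $\Phi$ is the standard Gaussian distribution function.

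A *PPT-assisted code* transmits half of a maximally entangled state of local dimension $|M|$ with $n$ uses of the channel. It may apply completely PPT-preserving operations before, between and after these uses. Let $\hat R^{\rm ppt}(n;\varepsilon)$ be the largest rate $\frac1n\ln|M|$ attainable with fidelity at least $1-\varepsilon$. Unassisted codes, the codes with classical post-processing (cpp) of [1], and adaptive two-way protocols are special cases.

For $\lambda\in\mathbb C$ and $R\in\mathbb R$ define
$$
\nu(\lambda):=\tfrac12\big(|\lambda+d+1|+|\lambda-d+1|\big),
$$
$$
\Psi_R(\lambda):=\min\big\{\ln(1+|\lambda|),\ \ln\nu(|\lambda|)-R,\ \ln\nu(\lambda)-R\big\}. \tag{1}
$$
Let $u_R$ be the largest subharmonic function on $\mathbb C$ with $u_R\le\Psi_R$, and let $v_R(\lambda):=\ln(1+|\lambda|)-u_R(\lambda)\ge0$. With $\lambda_p:=p/(1-p)$, set
$$
Q(p):=\max\{R\ge0:\ v_R(\lambda_p)=0\}. \tag{2}
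$$
This is a classical obstacle problem in the plane. It involves no regularization and no optimization over operators.

### A. The achievable region

**Result 1.** *For $0<p<q$ and $\varepsilon\in(0,1)$, let $p_n:=p-\sqrt{p(1-p)/n}\;\Phi^{-1}(\varepsilon)$. Then*
$$
Q(p_n)-O(n^{-0.51})\ \le\ \hat R^{\rm ppt}(n;\varepsilon)\ \le\ Q(p_n)+O(n^{-2/3}\ln n). \tag{3}
$$
*In particular, the PPT-assisted quantum capacity of $\mathcal D_p$ is $Q(p)$.*

Both remainders are $o(n^{-1/2})$, so (3) determines the second-order term. It can be put in the familiar form.

**Result 2.** *The one-sided derivatives $Q'_\pm(p)$ exist for all $p\in(0,q)$, agree outside a countable set, and satisfy*
$$
0<\frac{Q(p)}{1-p}\le -Q'_\pm(p)\le\frac{d-1}{p}.
$$
*Let $V^\varepsilon(p):=p(1-p)\,Q'_\pm(p)^2$, with the right derivative for $\varepsilon\le\frac12$ and the left derivative for $\varepsilon>\frac12$. Then*
$$
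\hat R^{\rm ppt}(n;\varepsilon)=Q(p)+\sqrt{\frac{V^\varepsilon(p)}{n}}\;\Phi^{-1}(\varepsilon)+o(n^{-1/2}). \tag{4}
$$

For qubits, the outer bound of [1] has the form (4) with $\ln2-h(p)$ in place of $Q(p)$. Since $Q(p)<\ln 2-h(p)$ (see [7] and Section IV B), our outer bound is stronger already at first order. It cannot be improved, to second order, by any argument that remains valid under PPT assistance.

Our inner bound does use PPT operations. We make no achievability claim for codes assisted only by classical communication.

### B. Rates above capacity

Let $F(n;R)$ be the best fidelity of a PPT-assisted code with $|M|\ge e^{nR}$.

**Result 3.** *For every $n$ and $R$ we have $F(n;R)\le e^{-nv_R(\lambda_p)}$. For $0<R<\ln d$,*
$$
\ln F(n;R)=-n\,v_R(\lambda_p)+O(n^{0.48}).
$$

The inequality has no prefactor and is valid at every blocklength. Every subharmonic function below (1) bounds $v_R$ from above, and thus yields an achievable exponent.

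## III. Notation and Codes

The letters $c,C$ denote positive constants that may change from line to line. They are uniform for $R$ in compact subsets of $(0,\ln d)$. In asymptotic statements $n$ is sufficiently large.

We often write $\lambda=e^s$ with $s=t+i\theta$, and $u(t,\theta)$ for $u(e^{t+i\theta})$. Put $g(t):=\ln(1+e^t)$ and $t_{\rm s}:=\ln(d-1)$. We use
$$
\nu(\lambda)\ge\max\{d,|1+\lambda|\},\qquad \nu(r)=\max\{d,1+r\}\quad(r\ge0).
$$

Let $\phi$ be the maximally entangled state on $\mathbb C^d\otimes\mathbb C^d$ and $\tau:=(1-\phi)/(d^2-1)$. The Choi state of $\mathcal D_p$ is $\omega_p=(1-p)\phi+p\tau$. The channel can be simulated by teleportation through $\omega_p$ [12], so every code is a PPT operation on $\omega_p^{\otimes n}$. Conversely, the parties can share $\omega_p^{\otimes n}$, distill, and teleport. By Rains' theorem [3], the optimal fidelity for dimension $|M|$ is therefore
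$$
\max\big\{\operatorname{tr}[W\omega_p^{\otimes n}]:\ 0\le W\le1,\ \|W^\Gamma\|_\infty\le1/|M|\big\}, \tag{5}
$$
where $\Gamma$ is the partial transpose.

By twirling and permuting the copies we may take $W=\sum_kw_kP_k$. Here $P_k$ is the sum of all tensor products with $k$ factors $1-\phi$ and $n-k$ factors $\phi$. Associate with $W$ the polynomial
$$
f(\lambda):=\operatorname{tr}\big[W(\phi+\lambda\tau)^{\otimes n}\big]=\sum_{k=0}^n\binom nk w_k\lambda^k .
$$
We call $w_k$ the *weights* of $f$, and call $W$ a *test* if $0\le w_k\le1$ for all $k$. Its fidelity is
$$
f(\lambda_p)/(1+\lambda_p)^n=\mathbb E[w_K],\qquad K\sim\mathrm{Bin}(n,p).
$$

**Lemma 1.** *For real weights, let $\|f\|_\nu:=\sup_\lambda|f(\lambda)|/\nu(\lambda)^n$. Then $\|f\|_\nu\le\|W^\Gamma\|_\infty\le(n+1)\|f\|_\nu$.*

*Proof.* The operator $(\phi+\lambda\tau)^\Gamma$ is scalar on the symmetric and on the antisymmetric subspace. Its traces there are $a=(\lambda+d+1)/2$ and $b=(\lambda-d+1)/2$. Let $y_j$ be the eigenvalue of $W^\Gamma$ on $j$ antisymmetric and $n-j$ symmetric factors. Then
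$$
f=\sum_j\binom nj y_ja^{n-j}b^j,\qquad \nu=|a|+|b|,
$$
which gives the first inequality. Putting $z=b/a$ gives $|\sum_j\binom nj y_jz^j|\le\|f\|_\nu(1+|z|)^n$ for all $z$. The second inequality follows from Cauchy's estimate and $e^{nh(j/n)}\le(n+1)\binom nj$. ∎

## IV. Proofs: Outer Bounds

### A. A metaconverse

The function $\ln|1+\lambda|-R$ is subharmonic and lies below $\Psi_R$ for $R\ge0$, and $\Psi_R$ is continuous. Hence $u_R$ exists, and it is harmonic wherever $u_R<\Psi_R$.

**Lemma 2.** *Every test with $\|W^\Gamma\|_\infty\le e^{-nR}$ satisfies $|f|\le e^{nu_R}$ on $\mathbb C$.*

*Proof.* Since $0\le w_k\le1$, we have $|f(\lambda)|\le f(|\lambda|)\le(1+|\lambda|)^n$. Apply Lemma 1 at both $\lambda$ and $|\lambda|$. This shows that the subharmonic function $\frac1n\ln|f|$ lies below $\Psi_R$. ∎

Evaluating at $\lambda_p$ proves the inequality in Result 3.

### B. Properties of the envelope

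**Lemma 3.** *Let $R\ge 0$.*

(a) *$u_R$ is 1-Lipschitz in $\lambda$ and 2-Lipschitz in $s$. In $R$ it is 1-Lipschitz, nonincreasing and concave.*

(b) *$u_R(t,\theta)$ is even in $\theta$ and nonincreasing for $\theta\in[0,\pi]$. The function $u_R(t,0)$ is convex, and equals $g(t)-R$ for $t\ge t_{\rm s}$.*

(c) *$v_R(\lambda_p)$ is nondecreasing in $p\in(0,q]$. For $0<R<\ln d$ there is $p_R\in(0,q)$ such that $v_R(\lambda_p)=0$ exactly when $p\le p_R$.*

(d) *For $0<p<q$ and $0<a<1$,*
$$
0<Q(p)\le\ln d-h(p)-p\ln(d-1),\qquad 0\le Q((1-a)p)-Q(p)\le(d-1)a .
$$

*Proof.* (a) The function $\Psi_R$ has all these properties. They pass to $u_R$ because translations, dilations, rotations and convex combinations preserve subharmonicity.

(b) For fixed $r$, $\nu(re^{i\theta})$ is a concave function of $\cos\theta$. Its minimum with $\nu(r)$ is therefore nondecreasing in $\cos\theta$, so $\Psi_R$ has the asserted symmetry and monotonicity.

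Let $\lambda\mapsto\lambda^*$ be the reflection in a line through $0$ other than the real axis. On the side containing the positive axis, replace $u_R(\lambda)$ by $\max\{u_R(\lambda),u_R(\lambda^*)\}$. The new function is subharmonic and lies below $\Psi_R$, so it equals $u_R$. This proves monotonicity in $\theta$.

Convexity now follows from Hadamard's three circles theorem. The value for $t\ge t_{\rm s}$ follows from $\ln|1+\lambda|-R\le u_R\le\ln\nu(|\lambda|)-R$.

(c) For $x\in\mathbb C^2$ define the homogeneous extensions
$$
\hat u_R(x):=\ln|x_0|+u_R(x_1/x_0),\qquad \hat\nu(x):=|x_0|\,\nu(x_1/x_0).
$$
The function $\hat\nu$ is a norm, dominates $|x_0+x_1|$, and is monotone on the positive quadrant. For a probability vector $\pi$ let
$$
T_ax:=(1-a)x+a(x_0+x_1)\pi .
$$
This map has nonnegative entries, contracts $|x_0|+|x_1|$, and expands $\hat\nu$ by at most $1-a+a\hat\nu(\pi)$. Moreover, $\lambda\mapsto\hat u_R(T_a(1,\lambda))$ is subharmonic, the possible singularity being removable. Maximality gives
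$$
\hat u_R(T_ax)\le\hat u_{R'}(x),\qquad R'=R-\ln\big(1-a+a\hat\nu(\pi)\big). \tag{6}
$$
For $\pi=(1-q,q)$ we have $\hat\nu(\pi)=1$. Since $v_R(\lambda_p)=-\hat u_R(1-p,p)$, the monotonicity in $p$ follows.

By (b), $v_R(\lambda_p)=R$ for $p\ge q$. Next choose $p_0\in(0,\frac12)$ with $h(p_0)+p_0\ln(d+1)<\ln d-R$. As $\|P_k^\Gamma\|_\infty\le\binom nk(d+1)^kd^{-n}$, the test
$$
W_0:=\sum_{k\le p_0n}P_k\quad\text{satisfies}\quad\|W_0^\Gamma\|_\infty\le e^{-nR}. \tag{7}
$$
Its fidelity tends to one for $p<p_0$. Lemma 2 then gives $v_R(\lambda_p)=0$ for these $p$.

(d) The state $\omega_p$ is distillable for $p<q$ [13], so Lemma 2 gives $Q(p)>0$. If $v_R(\lambda_p)=0$, the convex function $u_R(t,0)$ touches $g$ from below at $\ln\lambda_p$. It therefore lies above the tangent there:
$$
u_R(t,0)\ge h(p)+pt\quad\text{for all }t. \tag{8}
$$
Taking $t=t_{\rm s}$ gives the upper bound on $Q$. The last assertion follows from (c) and from (6) with $\pi=(1,0)$, for which $\hat\nu(\pi)=d$. ∎

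The upper bound in (d) is the Rains bound. Its strictness, due to [7], can be seen directly from (2). Equality would make (8) an equality on $[\ln\lambda_p,t_{\rm s}]$. By the maximum principle, $u_R-h(p)-pt$ would then vanish on the corresponding closed annulus. Just outside this annulus, near $\lambda=-(d-1)$, the last entry of (1) bounds the same function by $C(\theta-\pi)^2-p(t-t_{\rm s})$. This contradicts the sub-mean inequality at $\lambda=-(d-1)$.

The second-order term depends on how $v_R$ leaves zero. We use the following classical theorem [14–16].

*Let $v\ge0$ solve $\nabla^2v=a\,1_{\{v>0\}}$, with $a$ smooth and positive, and let $0\in\partial\{v>0\}$. Then one of two cases occurs.*

1. *Every blow-up limit of $v(\rho s)/\rho^2$, as $\rho\to0$, is a homogeneous quadratic polynomial.*
2. *Near $0$ the free boundary is a smooth curve, and $v$ is smooth up to it from the side $\{v>0\}$.*

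*In the second case the conclusion holds, with uniform estimates, for all solutions sufficiently close to $v$ in the supremum norm.*

**Lemma 4.** *Let $0<R<\ln d$ and $t_R:=\ln\lambda_{p_R}$. Then $\Psi_R=g$ for $t\le t_R+c$, and*
$$
u_R(t_R+x,\theta)=g(t_R)+p_Rx+\tfrac12p_R(1-p_R)\min\{x,0\}^2+O(|x|^3+|\theta|^3) \tag{9}
$$
*near $(x,\theta)=(0,0)$, locally uniformly in $R$. Moreover, $p_R$ is continuous in $R$, and $p_{Q(p)}=p$.*

*Proof.* Inequality (8) at $t_{\rm s}$ gives $g(t_R)<\ln d-R$. Hence $\Psi_R=g$ for $t\le t_R+c$, and in this region $v_R$ solves $\nabla^2v_R=g''(t)1_{\{v_R>0\}}$. By Lemma 3, $v_R$ vanishes on the real axis to the left of $t_R$, and it is positive for all $t>t_R$ and all $\theta$. In particular, $u_R$ is harmonic for $t_R<t<t_R+c$.

On this strip consider
$$
J(\lambda):=-\frac{\partial}{\partial a}\,\hat u_R\big(T_a(1,\lambda)\big)\Big|_{a=0},\qquad \pi=(1-q,q).
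$$
Locally $\hat u_R$ is the real part of a holomorphic function, so $J$ is harmonic. By (6) it is nonnegative. On the positive axis it equals $(q-p)\frac{d}{dp}v_R(\lambda_p)$, so it does not vanish identically.

Harnack's inequality in a disc tangent to the strip at $t_R$ now gives $J(t_R+x,0)\ge cx$. Integrating, $v_R(t_R+x,0)\ge cx^2$ for small $x>0$, whereas $v_R(t_R-x,0)=0$. No blow-up limit can therefore be a homogeneous quadratic polynomial.

The second case of the theorem applies. By symmetry the free boundary is perpendicular to the real axis, so
$$
v_R(t_R+x,\theta)=\tfrac12g''(t_R)\max\{x,0\}^2+O(|x|^3+|\theta|^3).
$$
Since $g'(t_R)=p_R$ and $g''(t_R)=p_R(1-p_R)$, this is (9). The stability statement and Lemma 3(a) give uniformity and the continuity of $p_R$. Continuity and (2) imply $p_{Q(p)}=p$. ∎

### C. The outer bound in Result 1

Consider a test with $\|W^\Gamma\|_\infty\le e^{-nR}$, and write $k/n=p_R+y$. Lemma 2 gives $\binom nk w_ke^{kt}\le e^{nu_R(t,0)}$. Take $t=t_R+x$ with small $x\ge0$. By (9),
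$$
\ln w_k\le\ln(n+1)+n\big[D(p_R+y\,\|\,p_R)-xy+Cx^3\big],
$$
where $D$ is the binary relative entropy. Since $D(p_R+y\|p_R)\le Cy^2$, the choice $x=c\sqrt y$ yields
$$
w_k\le(n+1)\,e^{-cny^{3/2}}\qquad(0\le y\le c). \tag{10}
$$

Now let $p':=p_n-2n^{-2/3}\ln n$ and $R:=Q(p')$, so that $p_R=p'$. By (10) and a Chernoff bound for $y>c$, the fidelity is at most
$$
\Pr\big[K\le np_n-n^{1/3}\ln n\big]+O(1/n).
$$
By the Berry–Esseen theorem this is at most $1-\varepsilon-cn^{-1/6}\ln n$. Thus $\hat R^{\rm ppt}(n;\varepsilon)\le Q(p')$, and Lemma 3(d) gives the upper bound in (3). ∎

## V. Proofs: Inner Bounds

We first construct a polynomial whose weights are close to one on the typical values of $K$, but may be slightly negative elsewhere. We then restore positivity by adding a small multiple of a second polynomial.

### A. Two approximation lemmas

Fix $R\in(0,\ln d)$, regard $g$ as the function $\ln(1+|\lambda|)$, and put
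$$
N:=\lceil n^{0.48}\rceil,\qquad U:=(n-N)u_R+Ng .
$$
Since $1+|\lambda|\le2\nu(\lambda)$,
$$
nu_R\le U\le ng,\qquad U\le n(\ln\nu-R)+O(N). \tag{11}
$$
Define $e_k$ by
$$
\binom nk e_k:=\inf_t e^{U(t,0)-kt}.
$$
By Cauchy's estimate and Lemma 3(b), a polynomial bounded by $e^U$ has weights bounded by $e_k$. Also $e_k\le n+1$.

**Lemma 5.** *Let $\chi$ be a smooth function supported in a fixed compact annulus, with $0\le\chi\le1$ and $|\nabla\chi|\le n^6$. Let $f_0$ be holomorphic near $\operatorname{supp}\chi$, with $|f_0|\le\eta e^U$ on $\operatorname{supp}\nabla\chi$. Suppose $\chi(\bar\lambda)=\chi(\lambda)$ and $f_0(\bar\lambda)=\overline{f_0(\lambda)}$. Then there is a real polynomial $f$ of degree at most $n$ with*
$$
|f-\chi f_0|\le n^8\eta\,e^U\quad\text{on }\mathbb C .
$$

*Proof.* Hörmander's theorem [17] states that, for subharmonic $\varphi$, the equation $\bar\partial\xi=\alpha$ has a solution with
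$$
\int|\xi|^2e^{-\varphi}(1+|\lambda|^2)^{-2}\le\int|\alpha|^2e^{-\varphi}.
$$
Take $\alpha=f_0\bar\partial\chi$ and $\varphi=2(U-g)$. Then $\int|\xi|^2e^{-2U}(1+|\lambda|)^{-2}\le C\eta^2n^{12}$.

On the disc of radius $\delta=(1+|\lambda|)/n$ about $\lambda$, the function $U$ varies by $O(1)$. The Cauchy–Pompeiu formula on this disc gives
$$
|\xi(\lambda)|\le C\big(\delta^{-1}\|\xi\|_{L^2}+\delta\|\alpha\|_\infty\big)\le Cn^7\eta\,e^{U(\lambda)} .
$$
Thus $f=\chi f_0-\xi$ is entire and $O(|\lambda|^n)$ at infinity. Averaging it with $\overline{f(\bar\lambda)}$ makes it real. ∎

**Lemma 6.** *There is a polynomial $f_+$ of degree at most $n$ whose weights satisfy*
$$
e_k\le w_k^+\le e^{n^{0.23}}\quad(0\le k\le n),\qquad\text{and}\qquad \|f_+\|_\nu\le e^{-nR+O(n^{0.48})}.
$$

The proof is in the appendix.

*Proof of the remainder of Result 3.* By Lemmas 1 and 6, $e^{-Cn^{0.48}}f_+$ is the polynomial of a test that is feasible in (5) for $|M|=\lceil e^{nR}\rceil$. Choose an integer $k$ within one of a subgradient of $U(\cdot,0)$ at $\ln\lambda_p$. Outside a fixed interval $U(t,0)-ng(t)$ is locally constant, so the infimum defining $e_k$ is attained at bounded $t$. Hence
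$$
f_+(\lambda_p)\ge\binom nk e_k\lambda_p^k\ge e^{U(\lambda_p)-O(1)}\ge e^{nu_R(\lambda_p)-O(1)} .
$$
Dividing by $(1+\lambda_p)^n$ gives the claim. ∎

### B. The inner bound in Result 1

**Proposition 7.** *Let $\Delta:=n^{0.49}$. There is a test with $\|W^\Gamma\|_\infty\le e^{-nR+O(n^{0.48})}$ and*
$$
w_k\ge1-O(n^{-1/4})\qquad\text{for}\qquad np_R-\sqrt n\ln n\le k\le np_R-2\Delta. \tag{12}
$$

*Proof.* Set
$$
\ell:=n^{-0.258},\qquad \sigma^2:=\frac{\Delta}{4\ell},\qquad G:=\frac{\Delta\ell}{10}=\frac{n^{0.232}}{10}.
$$
Let $\gamma(l)\propto e^{-l^2/2\sigma^2}$ be a probability distribution on $\mathbb Z$. For $0<k<n$, let $t_k$ minimize $U(t,0)-kt$. For $k\le np_R$ we have $t_k=\ln\frac{k}{n-k}$. The cases $k=0,n$ below are understood as the limits $t_k\to\mp\infty$.

*One Gaussian bump.* Fix an integer $j$ with $\Delta_j:=np_R-j\in[\Delta,\,2\sqrt n\ln n]$, and define
$$
f_0(e^s):=\binom nj e^{js}\sum_{l\in\mathbb Z}\gamma(l)\,e^{l(s-t_j)} .
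$$
Write $t=t_R+x$. We have $\binom nj e^{jt}\le\exp\big(ng(t_R)+np_Rx-\Delta_jx\big)$. By Poisson summation, the sum over $l$ has modulus at most $3\exp\big(\sigma^2((t-t_j)^2-\theta^2)/2\big)$ for $|\theta|\le\pi$. Also $t_R-t_j=O(n^{-1/2}\ln n)$. Combining these facts with (9) and (11) gives, for $|x|,|\theta|\le2\ell$,
$$
U(t,\theta)-\ln|f_0(t,\theta)|\ge B(x,\theta)-O(n\ell^3), \tag{13}
$$
where
$$
B(x,\theta):=\Delta_jx+\tfrac n2p_R(1-p_R)\min\{x,0\}^2+\tfrac{\sigma^2}2(\theta^2-x^2).
$$
With $U(t,0)$ in place of $U(t,\theta)$, inequality (13) holds for all $|\theta|\le\pi$. The error term is $n\ell^3=n^{0.226}=o(G)$.

For $0\le x\le2\ell$ we have $B(x,0)\ge\frac34\Delta x$. For $x<0$ we have $B(x,0)\ge cnx^2-\Delta_j|x|$. This is always at least $-O(\ln^2n)$, and it is at least $cn\ell^2$ when $x\le-\ell$. Finally, $\sigma^2\ell^2/2=\Delta\ell/8$. Hence the right side of (13) is at least $-O(n^{0.226})$ throughout, and at least $G$ when $\max\{|x|,|\theta|\}\ge\ell$.

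Take a symmetric cutoff $\chi$ that equals one on $\max\{|x|,|\theta|\}\le\ell$ and is supported in $\max\{|x|,|\theta|\}<2\ell$. Lemma 5 with $\eta=e^{-G}$ gives a real polynomial $f^{(j)}$ with $|f^{(j)}|\le e^{U+O(n^{0.226})}$.

Compute its $k$-th coefficient on the circle $t=t_k$. Let $\iota_k:=1$ if $|t_k-t_R|<\ell$, and $\iota_k:=0$ otherwise. On that circle, $|\chi f_0-\iota_kf_0|\le e^{U(t_k,0)-G}$. The weights of $f^{(j)}$ are therefore
$$
\iota_k\,\gamma(k-j)\,\frac{\binom nj e^{jt_j}}{\binom nk e^{kt_j}}+O(n^8e^{-G}e_k). \tag{14}
$$
If $\iota_k=1$, then $k/n=p_R+O(\ell)$ by convexity and (9). Comparing consecutive binomial coefficients shows that the fraction in (14) is then $\exp\big(O((|k-j|+1)^2/n)\big)$.

*Summing the bumps.* Sum (14) over all admissible $j$. The main term is nonnegative and at most $1+O(\sigma^2/n)$. For $k$ as in (12) it is at least $1-O(\sigma^2/n)$, because there $\iota_k=1$ and $\sigma\ln n\ll\Delta$. Note that $\sigma^2/n\le n^{-1/4}$. The summed error has modulus at most $n^{10}e^{-G}e_k$.

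Now add $n^{10}e^{-G}f_+$. By Lemma 6 all weights become nonnegative. They differ from the main term by at most $2n^{10}\exp(n^{0.23}-G)$, which is smaller than any power of $1/n$. Dividing by $1+Cn^{-1/4}$ gives a test satisfying (12). The norm bound follows from (11) and Lemmas 1 and 6. ∎

Apply the proposition with $p':=p_n+3\Delta/n$ and $R:=Q(p')$. By the Berry–Esseen theorem, the fidelity is at least
$$
\big(1-O(n^{-1/4})\big)\Pr\big[np'-\sqrt n\ln n\le K\le np_n+\Delta\big]\ \ge\ 1-\varepsilon+cn^{-0.01}-O(n^{-1/4}).
$$
This exceeds $1-\varepsilon$. Hence $\hat R^{\rm ppt}(n;\varepsilon)\ge Q(p')-O(n^{-0.52})$, and Lemma 3(d) completes the proof of Result 1. ∎

### C. The dispersion

*Proof of Result 2.* We first bound the slope of $Q$ away from zero. Take the test of Proposition 7 at $R=Q(p)$. Fix $0<a<p$ and insert $\tau$ into $j=\lfloor an\rfloor$ of its inputs. This gives a test on $n-j$ copies with weights $w_{k+j}$. Since $\tau$ is PPT, the norm of the partial transpose does not increase.

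By (12), the new test has fidelity $e^{-o(n)}$ at noise level $(p-a)/(1-a)$. Lemma 2 and continuity in $R$ give
$$
Q\Big(\frac{p-a}{1-a}\Big)\ge\frac{Q(p)}{1-a}.
$$
Together with Lemma 3(d), this shows that $Q$ is locally bi-Lipschitz with the stated bounds on its slopes. Its inverse is $R\mapsto p_R$.

Next let $R$ be a convex combination of $R_1$ and $R_2$, put $\delta=|R_1-R_2|$, and let $\bar p$ be the same combination of $p_{R_1}$ and $p_{R_2}$. Concavity in $R$ and (8) give
$$
u_R(t,0)\ge h(\bar p)+\bar pt-C\delta^2 .
$$
Comparing with (9) at $t_R+x$, for $x>0$, yields $(\bar p-p_R)x\le C(\delta^2+x^3)$. The choice $x=\delta^{2/3}$ gives $p_R\ge\bar p-C\delta^{4/3}$.

The quotient $\kappa(\delta):=(p_{R+\delta}-p_R)/\delta$ therefore satisfies $\kappa(\delta')\ge\kappa(\delta)-C\delta^{1/3}$ for $\delta/2\le\delta'\le\delta$. Summing a geometric series extends this to all $0<\delta'<\delta$. Thus $\kappa(\delta)$ converges as $\delta\downarrow0$. The left derivative is treated in the same way.

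For any real function, the set where both one-sided derivatives exist and differ is countable. Finally, expanding $Q(p_n)$ in (3) gives (4). ∎

## VI. Conclusion

The first two terms of the PPT-assisted coding rate of the depolarizing channel are determined by the obstacle (1). The result also gives second-order outer bounds for unassisted, cpp-assisted and two-way assisted codes.

Several questions remain. We have not found a closed form for $Q$; the elliptic solution in [10] suggests looking for one. We have not excluded a countable set of corners of $Q$, although Results 1 and 2 hold at such points too. The third-order term is open. Our inner bound is asymptotic, and its constants are not meant for short blocks. Finally, we do not know how much of the region can be reached with two-way classical communication alone.

## Appendix: Proof of Lemma 6

We replace $U$ by a harmonic function in a thin neighborhood of the positive axis and exponentiate. The width of the neighborhood is adapted to the Riesz measure $\mu:=\nabla^2U/2\pi$. All functions are regarded as functions of $s=t+i\theta$.

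Choose $t_-$ with $g'(t_-)=p_0/3$, where $p_0$ is as in (7), and put $t_+:=t_{\rm s}+1$. For bounded $t$, the measure $\mu$ has three properties:

- It dominates $cN$ times area.
- It gives mass at most $Cnr$ to a disc of radius $r$, by Lemma 3(a).
- Its density is at most $n$ for $t\le t_R+c$, by the obstacle equation in the proof of Lemma 4.

**Step 1: the neighborhood.** Define the lens
$$
L(t_0,\rho):=\Big\{t_0+z:\ \Big|\arg\frac{\rho+z}{\rho-z}\Big|<\frac\pi3\Big\}.
$$
It is convex, and its boundary arcs have slope at most $\sqrt3$ in modulus. For a real point $t\in L$ put $r:=\rho-|t-t_0|$. The lens contains the disc of radius $r/2$ about $t$, and its half-height at $t$ is at most $\sqrt3\,r$.

The map $\zeta=\big(\frac{\rho+z}{\rho-z}\big)^{3/2}$ takes $L$ onto the right half-plane. Hence its Green function satisfies
$$
G_L(t_0,s)=\ln\Big|\frac{1+\zeta}{1-\zeta}\Big|\ge\frac{2\operatorname{Re}\zeta}{|1+\zeta|^2}\ge c\Big(\frac{\operatorname{dist}(s,\partial L)}{\rho}\Big)^{3/2}. \tag{A1}
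$$
For the last step, assume $\operatorname{Re}z\le0$ by symmetry. Then $|\zeta|\le1$, and Koebe's theorem gives $\operatorname{Re}\zeta\ge c|\zeta|\operatorname{dist}(s,\partial L)/|\rho+z|$.

Put $A:=\ln^4n$. For each $t_0\in[t_-,t_+]$ choose $\rho(t_0)$ so that
$$
\int G_L(t_0,\cdot)\,d\mu=A .
$$
The integral is continuous in $(t_0,\rho)$, strictly increasing in $\rho$, and at least $cN\rho^2$. So $\rho(t_0)$ is continuous and at most $\rho_*:=Cn^{-0.24}\ln^2n$.

Let $S$ be the union of these lenses. It has the form $\{|\theta|<b(t)\}$ and is simply connected. Let $H$ be harmonic in $S$ and equal to $U$ outside $S$, and put $E:=H-U$. Then $H$ is subharmonic, $E\ge0$, and domain monotonicity gives
$$
E(t)\ge A\qquad(t_-\le t\le t_+). \tag{A2}
$$

Write $\delta(s):=\operatorname{dist}(s,\partial S)$. From each $s_0\in\partial S$ a vertical ray runs outside $S$. The real part of a suitable branch of $(s-s_0)^{1/4}$ is therefore a barrier, and
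$$
H(s)\le U(s_0)+Cn|s-s_0|^{1/4}\qquad(s\in S). \tag{A3}
$$
In particular, $E\le1$ where $\delta\le n^{-5}$.

The function $H$ is even in $\theta$ and nonincreasing for $\theta\in[0,\pi]$. To see this, take a small $a>0$ and consider $H(s+ia)-H(s)$ on $S\cap\{\theta>-a/2\}$. It is subharmonic there. It vanishes on $\theta=-a/2$, and it is nonpositive on the rest of the boundary by Lemma 3(b). The maximum principle gives the claim.

**Step 2: the cost of the replacement.** We show that
$$
H\le U+n^{0.46},\qquad H\le ng+n^{0.225}. \tag{A4}
$$

For a function $Y$ on $S$, let $Y^\sharp(s)$ be $Y(s)$ minus the mean of $Y$ on the circle of radius $\delta(s)/8$ about $s$. We use the following principle:

> If $Y$ is continuous, $Y\le1$ where $\delta\le n^{-5}$, and $Y^\sharp\le\beta$ wherever $Y>0$, with $\beta\ge1$, then $Y\le C\beta\ln n$.

To prove it, let $\Lambda$ be the logarithm of the conformal radius of $S$. It satisfies $\delta\le e^\Lambda\le4\delta$ and $\nabla^2\Lambda=-4e^{-2\Lambda}$, so $\Lambda^\sharp\ge c$. Maximize $Y-(2\beta/c)\Lambda$ over $\{\delta\ge n^{-5}/2\}$. A maximum point with $\delta\ge n^{-5}$ has $Y^\sharp\ge2\beta$, and hence $Y\le0$. In all cases $Y\le1$ at the maximum point. Since $\Lambda$ varies by $O(\ln n)$ on this set, the principle follows.

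Now take $s\in S$ with $\theta\ge0$, and write $\delta=\delta(s)$. Some lens of our family contains $s+i\delta/2$. By the slope bound, it also contains the disc of radius $\delta/4$ about $s$. By (A1), the concentric disc of radius $\delta/8$ has mass at most $CA(\rho_*/\delta)^{3/2}$. Jensen's formula therefore gives
$$
E^\sharp(s)\le C+C\ln n\cdot\min\big\{A(\rho_*/\delta)^{3/2},\ n\delta\big\}\le n^{0.457}.
$$
The principle yields the first inequality in (A4).

For the second, take $Y:=E-n^{-0.52}(ng-U)$. Where $Y>0$, the first inequality implies $v_R\le2n^{-0.02}$. By Lemmas 3 and 4, this forces $t\le t_R+o(1)$. There $\mu$ has density at most $n$, so $n\delta$ may be replaced by $n\delta^2$ in the minimum above. Consequently,
$$
Y^\sharp\le C+C\ln n\cdot A^{4/7}(n\rho_*^2)^{3/7}+Cn^{0.48}\rho_*^2\le n^{0.224}.
$$
Since $H-ng\le Y$, the principle gives the second inequality.

**Step 3: curvature on the axis.** Let $\Theta$ be holomorphic in $S$, real on the real axis, with $\operatorname{Re}\Theta=H$. By Step 1, $\operatorname{Im}\Theta'=-\partial_\theta H\ge0$ for $\theta\ge0$. In particular, $H$ is convex on the real part of $S$.

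Fix $t\in[t_-,t_+]$. Choose a lens $L(t_0,\rho)$ of our family whose half-height at $t$ is $b=b(t)$, and put $r:=\rho-|t-t_0|$. By (A2) and (A3), $\sqrt3\,r\ge b\ge n^{-4}$. We claim that
$$
\Theta''(t)\,r^2\ge c\ln^3n. \tag{A5}
$$

The variable $\zeta=\big(\frac{\rho+z}{\rho-z}\big)^3$ maps this lens onto $\mathbb C\setminus(-\infty,0]$. As a function of $\zeta$, $\Theta'$ has nonnegative imaginary part in the upper half-plane and is real on the positive axis. Its Nevanlinna representation gives $\beta\ge0$ and a positive measure $m$ on $[0,\infty)$ such that
$$
\operatorname{Im}\Theta'=\operatorname{Im}\zeta\,\Big(\beta+\int\frac{dm(y)}{|y+\zeta|^2}\Big),\qquad 
Z(\zeta):=\zeta\frac{d\Theta'}{d\zeta}=\beta\zeta+\int\frac{\zeta\,dm(y)}{(y+\zeta)^2}.
$$
Since $|y+\zeta|\ge(y+|\zeta|)\cos(\frac12\arg\zeta)$, we obtain
$$
\operatorname{Im}\Theta'\le2Z(|\zeta|)\tan\big(\tfrac12\arg\zeta\big).
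$$

Along the segment from $t$ to $t+ib$, the modulus $|\zeta|$ changes by a factor of at most $8$, and therefore so does $Z(|\zeta|)$. At $t$ we have $Z\le r\Theta''(t)/3$. Also $\partial_\theta\arg\zeta\ge3/(4r)$ on the segment, so $\pi-\arg\zeta\ge3(b-\theta)/(4r)$. Hence
$$
-\partial_\theta H(t+i\theta)\le\frac{C\,\Theta''(t)\,r^2}{b-\theta}.
$$
Integrate from $0$ to $b-n^{-5}$. By (A3), the value of $H$ at the upper endpoint is at most $U(t+ib)+1\le U(t)+1$. Thus $A\le E(t)\le C\Theta''(t)r^2\ln n+1$, which proves (A5).

Next write $\Theta'(t+z)=\sum_ja_jz^j$ for $|z|<r/2$. The $a_j$ are real, and the imaginary part is nonnegative on the upper half-disc. Using $|\sin j\alpha|\le j\sin\alpha$ on $[0,\pi]$, we get $|a_j|\le ja_1(2/r)^{j-1}$ for $j\ge1$. For $|\theta|\le cr$ it follows that
$$
\Theta(t+i\theta)=\Theta(t)+i\Theta'(t)\theta-\tfrac12\Theta''(t)\theta^2\big(1+O(|\theta|/r)\big). \tag{A6}
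$$
For $cr\le|\theta|\le\pi$, monotonicity and (A5) give
$$
H(t+i\theta)\le H(t)-c\ln^3n. \tag{A7}
$$
Finally, $|H|\le Cn$ on $S$, so $\Theta''(t)\le Cn/r^2\le Cn^9$.

**Step 4: the coefficients.** Choose a symmetric cutoff $\chi$, supported in $S$, that equals one on $\{\delta\ge n^{-5}\}$ and satisfies $|\nabla\chi|\le Cn^5$. By (A3) and Lemma 5, there is a real polynomial $f$ of degree at most $n$ with
$$
|f-\chi e^\Theta|\le n^9e^U,\qquad\text{and hence}\qquad |f|\le2n^9e^H. \tag{A8}
$$

On the real axis, $U=ng$ for $t\le t_R$, and $U=ng-(n-N)R$ for $t\ge t_{\rm s}$. Convexity of $H$ and (A4) therefore imply $\Theta'(t_-)<p_0n$ and $\Theta'(t_+)>qn$. Every integer $k\in[p_0n,qn]$ thus equals $\Theta'(t)$ for some $t\in[t_-,t_+]$.

Compute the $k$-th coefficient of $f$ on the circle through this $t$. By (A2) and (A5)–(A8), it equals
$$
e^{H(t)-kt}\left[\frac{1+o(1)}{\sqrt{2\pi\Theta''(t)}}+O\big(e^{-c\ln^3n}\big)+O\big(n^9e^{-A}\big)\right].
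$$
The bracket is at least $n^{-5}$. The coefficient is therefore at least $n^{-5}e^Ae^{U(t)-kt}\ge\binom nk e_k$. So the weights of $f$ are at least $e_k$ for $p_0n\le k\le qn$.

It remains to treat the two outer ranges. By (A4) and (A8), all weights of $f$ have modulus at most $n^{11}e^{n^{0.225}}$. For $k\ge qn$, Cauchy's estimate at $t=\ln\frac k{n-k}\ge t_{\rm s}$ bounds both the weight of $f$ and $e_k$ by $n^{11}\exp\big(n^{0.46}-(n-N)R\big)$. Define
$$
f_+(\lambda):=f(\lambda)+e^{n^{0.229}}\sum_{k\le p_0n}\binom nk\lambda^k+e^{n^{0.47}-(n-N)R}\,(1+\lambda)^n .
$$
Its weights satisfy $e_k\le w_k^+\le e^{n^{0.23}}$ for every $k$.

Each of the three summands has $\|\cdot\|_\nu\le e^{-nR+O(n^{0.48})}$. For the first this follows from (A8), (A4) and (11). For the second it follows from (7) and Lemma 1, and for the third from $|1+\lambda|\le\nu(\lambda)$. ∎
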